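\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Supersonic viscous flow past a plane obstacle]
{Steady viscous flow past an obstacle in the plane: all Reynolds numbers and all supersonic Mach numbers}
\author{Claude}
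\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves the existence of steady flows of a viscous barotropic gas past an obstacle of general shape in the plane, with the no-slip condition on the obstacle and prescribed density and velocity at infinity. The pressure law is of hard-sphere type, the Mach number of the far field is any number greater than one, and the Reynolds number is arbitrary. The corresponding incompressible question, Leray's plane exterior problem, is open. The velocity converges uniformly to its prescribed value, and the disturbance decays exponentially outside the Mach wedge. The main step is an $L^2$ bound along straight lines, which comes from the positivity of the relative energy flux near a supersonic state.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Description of the problem}

A long cylinder placed across a uniform stream generates a plane flow around its cross-section. The existence of a steady flow of this kind is one of the oldest questions about the Navier--Stokes equations, see \cite{Leray,Galdi}. We study it for a compressible fluid. Let $K\subset\R^2$ be compact and $\Omega=\R^2\setminus K$. The density $\rho$ and the velocity $u$ are required to satisfy
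\begin{equation}\tag{NS}\label{NS}
\left\{
\begin{aligned}
&\dv(\rho u)=0 &&\text{in }\Omega,\\
&\dv(\rho u\otimes u)+\nabla p(\rho)=\mu\Delta u+\lambda\nabla\dv u &&\text{in }\Omega,\\
&u=0 &&\text{on }\partial\Omega,\\
&(\rho,u)\to(\rho_\infty,u_\infty) &&\text{as }|x|\to\infty .
\end{aligned}
\right.
\end{equation}
Here $\mu>0$ and $\lambda\ge0$ are the shear and bulk viscosities. After a rotation, $u_\infty=(U,0)$ with $U>0$.

The gas has a maximal density $\rho^*\in(0,\infty)$, and its pressure satisfies
\begin{equation}\label{pressure}
p\in C([0,\rho^*))\cap C^1((0,\rho^*)),\quad p(0)=0,\quad p'>0\ \text{on }(0,\rho^*),\quad \lim_{\rho\uparrow\rho^*}p(\rho)=\infty .
\end{equation}
Such laws are said to be of hard-sphere type. With $y=\rho/\rho^*$, $A>0$ and $\gamma\ge1$, standard examples are the covolume law and the Carnahan--Starling law,
\[
p=A\Big(\frac{\rho}{1-y}\Big)^{\gamma},\qquad p=A\rho\,\frac{1+y+y^2-y^3}{(1-y)^3}.
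\]
The pressure, the sound speed and the Mach number of the far field are
\[
p_\infty=p(\rho_\infty),\qquad c=\sqrt{p'(\rho_\infty)},\qquad \M=U/c .
\]
We treat the whole range $\M>1$. The Reynolds number $\rho_\infty U\operatorname{diam}K/\mu$ is unrestricted.

\subsection{The far-field condition in two dimensions}

For large data, the energy method controls only the Dirichlet integral $\int|\nabla u|^2$ of approximate solutions. In three dimensions this bounds $u-u_\infty$ in $L^6$, so the far-field condition survives passage to the limit. In the plane, constants can be approximated in the Dirichlet seminorm by functions of compact support. A limit of approximate solutions may therefore lose the value $u_\infty$. This is the obstruction that Leray met in the incompressible case. We show that for $\M>1$ the equations themselves restore the $L^6$ bound.

\subsection{Toolbox}

\subsubsection{Notations}

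We write $B_R(x)$ for an open disc and $B_R=B_R(0)$. Let $d(x)=\dist(x,K)$. Fix $R_0$ with $\{d\le1\}\subset B_{R_0}$ and put $R_j=R_0+j$. Integrals with no indicated domain or measure are Lebesgue integrals over $\R^2$. Elements of $H^1_0(\Omega)$ are extended by zero. We set
\[
(\nabla u)_{ij}=\partial_ju_i,\quad \xi^\perp=(-\xi_2,\xi_1),\quad \curl u=\nabla^\perp\!\cdot u,\quad \St(\nabla u)=\mu\nabla u+\lambda(\dv u)I .
\]
The function $\theta:\R\to[0,1]$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Fix $0\le\chi\in C_c^\infty(B_1)$ with $\int\chi=1$, and let $\av{f}=\chi*f$ be the average at unit scale. For $f\ge0$ and measurable $A\subset\R^2$,
\begin{equation}\label{average}
\int_A f\le\int_{A+B_1}\av{f}.
\end{equation}
A unit vector $\xi$ is called \emph{admissible} if $u_\infty\cdot\xi>c$. The vector $(1,0)$ is admissible exactly when $\M>1$.

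\subsubsection{Enthalpy and energy flux}

By \eqref{pressure}, the enthalpy $\rho\mapsto\int_{\rho_\infty}^\rho p'(r)r^{-1}\dd r$ is a $C^1$ diffeomorphism of $(0,\rho^*)$ onto an interval $(h_0,\infty)$ with $-\infty\le h_0<0$. Let $\varrho$ be its inverse, extended by zero to $(-\infty,h_0]$ if $h_0$ is finite. Then $\varrho:\R\to[0,\rho^*)$ is continuous and nondecreasing. Define
\begin{equation}\label{PH}
P(h)=\int_0^h\varrho(s)\dd s=p(\varrho(h))-p_\infty,\qquad \HH(h)=h\varrho(h)-P(h).
\end{equation}
These are the pressure perturbation and the relative potential energy. For $h\in\R$ and $w\in\R^2$, the inviscid relative energy flux is
\begin{equation}\label{Phi}
\Phi(h,w)=\big(\tfrac12\varrho(h)|w|^2+\HH(h)\big)(u_\infty+w)+P(h)\,w .
\end{equation}

\subsubsection{Weak solutions}

A pair $(\rho,u)$ is a \emph{weak solution} of the first three lines of \eqref{NS} if the following conditions hold.
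\begin{itemize}
\item $0\le\rho<\rho^*$ a.e.\ in $\Omega$, and $p(\rho)\in L^2_\loc(\Omega)$.
\item $\phi u\in H^1_0(\Omega)$ for every $\phi\in C_c^\infty(\R^2)$.
\item In the sense of distributions, the continuity equation holds in $\R^2$ (with $u=0$ on $K$) and the momentum equation holds in $\Omega$.
\end{itemize}

\subsection{Main results}

The assumptions are collected below.

\medskip
\noindent{\bf Standing Hypotheses (SH):}
\begin{itemize}
\item $K\ne\emptyset$ is a finite union of compact connected sets, none of which is a single point, and $\Omega=\R^2\setminus K$ is connected;
\item $\mu>0$, $\lambda\ge0$, and $p$ satisfies \eqref{pressure};
\item $0<\rho_\infty<\rho^*$ and $\M>1$.
\end{itemize}
No symmetry or smoothness of $K$ is assumed. Polygons, cusped profiles, flat plates and systems of several bodies are all allowed.

\begin{theorem}\label{Thm-Existence}
Under {\bf (SH)}, problem \eqref{NS} has a weak solution $(\rho,u)$ such that
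\begin{equation}\label{main-L6}
\nabla u\in L^2(\Omega),\qquad \rho-\rho_\infty\in L^6(\Omega),\qquad u-u_\infty\in L^6(\Omega),
\end{equation}
and
\begin{equation}\label{main-strip}
\sup_{s\in\R}\int_{\Omega\cap\{s<x_1<s+1\}}\big(|\rho-\rho_\infty|^2+|u-u_\infty|^2\big)<\infty .
\end{equation}
\end{theorem}

The second result sharpens the sense in which the far-field condition holds. Let
\[
\mathcal W=\big\{x\in\R^2:\ x_1\ge\sqrt{\M^2-1}\,|x_2|\big\}
\]
be the Mach wedge.

\begin{theorem}\label{Thm-Far}
The solution constructed in Theorem \ref{Thm-Existence} has the following properties.
\begin{enumerate}
\item For every $2\le m<\infty$, one has $u\in W^{1,m}_\loc(\Omega)$ and $p(\rho)\in L^m_\loc(\Omega)$. In particular $u$ is continuous in $\Omega$. Moreover,
\[
\lim_{|x|\to\infty}\Big(|u(x)-u_\infty|+\|p(\rho)-p_\infty\|_{L^m(B_1(x))}\Big)=0 .
\]
\item Let $\Gamma$ be a closed cone with vertex $0$ such that $\Gamma\cap\mathcal W=\{0\}$. There are $C,\alpha>0$ such that, for all $x\in\Gamma$ with $|x|$ large,
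\[
|u(x)-u_\infty|+\|\nabla u\|_{L^2(B_1(x))}+\|p(\rho)-p_\infty\|_{L^2(B_1(x))}\le Ce^{-\alpha|x|}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
The theorems do not cover $\M\le1$ or the incompressible equations. Nor do they cover the law $p=\rho^\gamma$: the bound $\rho\le\rho^*$ is used throughout, and most seriously in the estimate of the Dirichlet integral in Lemma \ref{Lmm-Approx}. We make no claim about uniqueness or the absence of vacuum.
\end{remark}

\subsection{Outline of the construction}

Let $a$ be the smooth solenoidal field of Lemma \ref{Lmm-Hopf} below. It vanishes near $K$ and equals $u_\infty$ outside $B_{R_0}$. For $0<\eps<1$ we look for $(h,v)\in H^1(\R^2)\times H^1_0(\Omega)^2$ such that, with
\begin{equation}\label{variables}
\rho=\varrho(h),\qquad P=P(h),\qquad u=a+v,\qquad w=u-u_\infty,
\end{equation}
the following damped system holds:
\begin{equation}\tag{Ap}\label{Ap}
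\left\{
\begin{aligned}
&\dv(\rho u)=\eps(\Delta h-h) &&\text{in }\R^2,\\
&\rho u\cdot\nabla u+\tfrac12\dv(\rho u)\,v+\nabla P-\dv\St(\nabla u)=-\eps v &&\text{in }\Omega .
\end{aligned}
\right.
\end{equation}
By this we mean that
\begin{gather}
\int\big(\eps\nabla h\cdot\nabla\phi+\eps h\phi-\rho u\cdot\nabla\phi\big)=0,\label{W1}\\
\int\Big((\rho u\cdot\nabla u)\cdot\varphi-\tfrac12\rho u\cdot\nabla(v\cdot\varphi)-P\dv\varphi+\St(\nabla u):\nabla\varphi+\eps v\cdot\varphi\Big)=0\label{W2}
\end{gather}
for all $\phi\in H^1(\R^2)$ and $\varphi\in H^1_0(\Omega)^2$ with bounded support. All terms are integrable, since $\rho$ is bounded and $H^1_\loc\subset L^4_\loc$. The dissipation density of a solution is
\begin{equation}\label{Diss}
\D=\mu|\nabla u|^2+\lambda(\dv u)^2+\eps\big(|v|^2+|\nabla h|^2+h^2\big).
\end{equation}

The construction has three steps. We first show that a bound on $\int\D$ implies far-field estimates independent of $\eps$. We then solve \eqref{Ap} with such a bound. Finally we let $\eps\to0$ and prove that the densities converge strongly.

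\subsection{Methodology and novelties}

{\bf (I) Damping in the enthalpy variable.} The damping puts $h$ and $w$ in $L^2(\R^2)$, with norms that may blow up as $\eps\to0$. This makes the total energy flux through a line tend to zero as the line moves to infinity. Consequently the flux through every line that stays away from the obstacle is bounded by $\int\D$. Taking $h$ as the unknown keeps the density in $[0,\rho^*)$ and makes the singular pressure a Lipschitz function.

{\bf (II) Coercivity of the averaged flux.} For admissible $\xi$, the quantity $\Phi\cdot\xi$ is positive definite near the far-field state. It has no sign at large perturbations. Since the pressure is not controlled pointwise, we work with the averages $Z=(\av P,\av w)$. We prove that the averaged flux controls $|Z|^2$ wherever $|Z|\le\delta$, up to an error bounded by the local dissipation. Here $\delta>0$ is a fixed small number.

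{\bf (III) A logarithmic estimate on lines.} This is the main new step. Let $E(s)$ be the integral of $\min\{|Z|,\delta\}^2$ over the line $x\cdot\xi=s$, and let $N(s)$ be the dissipation near that line. If $|Z|<\delta$ on the whole line, then (I) and (II) bound $E(s)$. Otherwise a one-dimensional interpolation inequality bounds $E(s)N(s)$ from below. Since always $|E'|\le C\sqrt{EN}$, we find
\[
|(\log E)'|\le CN\quad\text{wherever $E$ is large}.
\]
Thus each doubling of $E$ costs a fixed amount of dissipation, and $E$ is bounded. The $L^6$ estimate follows by interpolation.

{\bf (IV) Compactness of the density.} We use the effective viscous flux method of Lions \cite{Lions}. In an unbounded domain one must also exclude oscillations that arrive from infinity. Exponential decay excludes them upstream. Downstream they could enter only where $u_1<0$, and the $L^6$ estimate makes that contribution vanish.

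\subsection{Historical remarks}

For incompressible fluids, Leray \cite{Leray} constructed plane exterior flows with finite Dirichlet integral and left their behaviour at infinity open. Finn--Smith \cite{FS} solved the problem at small Reynolds numbers. Flows with finite Dirichlet integral were analysed by Gilbarg--Weinberger \cite{GW} and Amick \cite{Amick}. Korobkov--Pileckas--Russo \cite{KPR1,KPR2} proved that these flows have a uniform limit at infinity and that Leray's solutions are nontrivial. Korobkov--Ren \cite{KR} identified the limit of Leray's solutions with $u_\infty$ at small Reynolds numbers. Recently Zhang \cite{Zhang} did so when the Dirichlet integrals of the approximations stay below $8\pi|u_\infty|^2$ in the limit. The problem at arbitrary Reynolds numbers remains open.

For compressible fluids, Galdi--Novotn\'y--Padula \cite{GNP} proved existence and uniqueness of plane isothermal flow past an obstacle for sufficiently small data. Further small-data results are due to Dutto--Novotn\'y \cite{DN} in the plane and to Novotn\'y--Padula \cite{NP} in three dimensions. The theory of large weak solutions goes back to Lions \cite{Lions}; see also \cite{NS}. Feireisl--Novotn\'y \cite{FN} used a hard-sphere pressure to obtain steady solutions in bounded domains with arbitrarily large boundary data, and we adopt this type of law from their work. Ne\v{c}asov\'a--Novotn\'y--Roy \cite{NNR} treated the time-dependent exterior problem for such a gas. We know of no earlier existence theorem for \eqref{NS} with $u_\infty\neq0$ and arbitrary Reynolds number.

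Several of our tools are classical. The field $a$ is a Hopf extension \cite{Hopf,Galdi}. Renormalization is due to DiPerna--Lions \cite{DL}, and the relative energy method is that of Dafermos \cite{Dafermos}. Artificial damping, together with the dependence of the signature of the entropy flux on the Mach number, is a standard device for kinetic half-space problems \cite{CGS,UYY,JLWY}. A flux of one sign across lines, there the enstrophy flux, is also used in \cite[Lemma 2.3]{Zhang}.

\subsection{Organization of the paper}

Section \ref{Sec:Prel} contains preliminary facts. Section \ref{Sec:Uniform} derives the uniform estimates for \eqref{Ap}. Theorems \ref{Thm-Existence} and \ref{Thm-Far} are proved in Sections \ref{Sec:Existence} and \ref{Sec:Far}. Section \ref{Sec:Hopf} constructs the field $a$.

\section{Preliminaries}\label{Sec:Prel}

From now on {\bf (SH)} is assumed. Constants may depend on the data in {\bf (SH)} and on a fixed admissible direction, but never on $\eps$.

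\subsection{Properties of the flux $\Phi$}

\begin{lemma}\label{Lmm-Phi}
For all $h\in\R$ and $w\in\R^2$, with $P=P(h)$,
\begin{equation}\label{Phi-upper}
|\varrho(h)-\rho_\infty|\le C\min\{1,|P|\},\qquad |\Phi(h,w)|\le C\big(P^2+|w|^2+|w|^3\big).
\end{equation}
If $\xi$ is admissible, there are $\delta\in(0,1)$ and $\kappa>0$ such that
\begin{equation}\label{Phi-lower}
\Phi(h,w)\cdot\xi\ge2\kappa\big(P^2+|w|^2\big)\qquad\text{whenever } P^2+|w|^2\le4\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\HH(h)=\int_0^h(\varrho(h)-\varrho(s))\dd s\ge0$. For $h<0$ we have $\HH\le-P$, and for $h>0$ we have $\HH\le\rho^*h\le\rho^*P/\rho_\infty$. Hence $\HH\le C|P|$.

The function $P$ is nondecreasing and $P'(0)=\rho_\infty>0$, so $P\to0$ forces $h\to0$. Since $\varrho'(0)=\rho_\infty/c^2$, it follows that
\[
\varrho(h)=\rho_\infty+O(P),\qquad \HH(h)=\frac{P^2}{2\rho_\infty c^2}+o(P^2)\qquad\text{as }P\to0 .
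\]
This gives the first bound in \eqref{Phi-upper}, and also $\HH\le C\min\{|P|,P^2\}$. Therefore $\HH\,|u_\infty+w|\le C(P^2+|P||w|)$, which gives the second bound.

Put $\mathcal E=\frac12\rho_\infty|w|^2+P^2/(2\rho_\infty c^2)$. Then $|P||w|\le c\,\mathcal E$. As $(P,w)\to0$,
\[
\Phi\cdot\xi=(u_\infty\cdot\xi)\,\mathcal E+Pw\cdot\xi+o(\mathcal E)\ge(u_\infty\cdot\xi-c)\,\mathcal E+o(\mathcal E).
\]
This proves \eqref{Phi-lower}.
\end{proof}

\subsection{The extension field $a$}

\begin{lemma}\label{Lmm-Hopf}
There is $a\in C^\infty(\R^2)^2$ with $\dv a=0$ that vanishes in a neighbourhood of $K$, equals $u_\infty$ on $\{d\ge1\}$, and satisfies
\begin{equation}\label{Hopf}
\rho^*\int|\nabla a|\,|v|^2\le\frac\mu2\int|\nabla v|^2\qquad\text{for all }v\in H^1_0(\Omega)^2 .
\end{equation}
\end{lemma}

The proof is postponed to Section \ref{Sec:Hopf}. In the notation \eqref{variables}, $v=w$ on $\{|x|\ge R_0\}$.

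\subsection{Two known results}

The first result is the dual form of the solvability of the divergence equation, see \cite[Section III.3]{Galdi}.

\begin{lemma}\label{Lmm-Necas}
Let $\OO$ be a bounded connected Lipschitz domain, and let $f\in L^2(\OO)$ have mean $f_\OO$. Then $\|f-f_\OO\|_{L^2(\OO)}\le C_\OO\|\nabla f\|_{H^{-1}(\OO)}$.
\end{lemma}

The second is the renormalization theorem of \cite{DL}, see also \cite{Lions,NS}.

\begin{lemma}\label{Lmm-DL}
Let $0\le\rho\le\rho^*$ and $u\in H^1_\loc(\R^2)^2$ satisfy $\dv(\rho u)=0$ in $\R^2$. Then, for every $b\in C^1([0,\rho^*])$ and $\phi\in C^1_c(\R^2)$,
\[
\int b(\rho)\,u\cdot\nabla\phi=\int\phi\,\big(\rho b'(\rho)-b(\rho)\big)\dv u .
\]
\end{lemma}

\section{Uniform estimates for the approximate problem \eqref{Ap}}\label{Sec:Uniform}

\subsection{Statement of the uniform estimates}

Throughout this section, $(h,v)$ is a solution of \eqref{Ap} such that
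\begin{equation}\label{C0}
\int\D\le C_0 .
\end{equation}
Constants may now depend on $C_0$ as well.

\begin{lemma}[Uniform estimates]\label{Lmm-Uniform}
Under \eqref{C0}, one has
\begin{gather}
\|w\|_{L^6(\R^2)}+\|\rho-\rho_\infty\|_{L^6(\R^2)}\le C,\label{U1}\\
\sup_{s\in\R}\int_{\{s<x_1<s+1\}}\big(|w|^2+|\rho-\rho_\infty|^2\big)\le C,\label{U2}\\
\sup_{|x|\ge R_1}\|P\|_{L^2(B_1(x))}\le C,\qquad \|P\|_{L^2(\OO)}\le C_\OO\quad\text{for every }\OO\Subset\Omega .\label{U3}
\end{gather}
For every admissible $\xi$ there are $C,\alpha>0$ such that
\begin{equation}\label{U4}
\int_{\{x\cdot\xi<s\}}\big(P^2+|w|^2+|\nabla u|^2\big)\le Ce^{\alpha s}\qquad\text{for }s\le-R_3 .
\end{equation}
\end{lemma}

The proof is completed in Subsection \ref{Subsec:Close}. Until then we fix an admissible $\xi$, with $\delta$ and $\kappa$ as in Lemma \ref{Lmm-Phi}, and use coordinates $x=s\xi+t\xi^\perp$. Define
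\[
Z=(\av P,\av w),\qquad g(x)=\Big(\int_{B_1(x)}\D\Big)^{1/2}.
\]
Since $|P|\le\rho^*|h|$ and $w\in H^1(\R^2)$, the function $Z$ is smooth and belongs to $L^2(\R^2)$. By \eqref{C0},
\begin{equation}\label{g-bound}
\|g\|_{L^\infty(\R^2)}+\|g\|_{L^2(\R^2)}\le C .
\end{equation}

\subsection{The energy flux through a line}

Set
\[
q=\Phi(h,w)-\St(\nabla u)^{T}w-\eps h\nabla h,\qquad Q(s)=\int_\R\av q(s\xi+t\xi^\perp)\cdot\xi\dd t .
\]

\begin{lemma}\label{Lmm-Q}
One has $Q\in W^{1,1}(\R)$, and
\begin{equation}\label{Q}
Q(s)=-\int_{\{x\cdot\xi<s\}}\av\D\quad(s<-R_1),\qquad Q(s)=\int_{\{x\cdot\xi>s\}}\av\D\quad(s>R_1).
\end{equation}
In particular, $Q(s)\le C_0$ for $|s|>R_1$.
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(\{|x|>R_0\})$. Test \eqref{W1} with $\phi h$, use $\rho\nabla h=\nabla P$, and integrate this term by parts. This gives
\[
\int\phi\,\big(\eps|\nabla h|^2+\eps h^2+P\dv u\big)=\int\big(\HH(h)u-\eps h\nabla h\big)\cdot\nabla\phi .
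\]
On the support of $\phi$ we have $v=w$. Testing \eqref{W2} with $\phi w$ gives
\[
\int\phi\,\big(\St(\nabla u):\nabla u+\eps|v|^2-P\dv u\big)=\int\big(\tfrac12\rho|w|^2u+Pw-\St(\nabla u)^Tw\big)\cdot\nabla\phi .
\]
Adding the two identities, we obtain $\dv q=-\D$ in $\{|x|>R_0\}$.

By \eqref{Phi-upper} and $h,w\in H^1(\R^2)$, we have $q\in L^1(\R^2)$. Hence $\av q\in W^{1,1}(\R^2)$ and $Q\in W^{1,1}(\R)$, so that $Q(\pm\infty)=0$. For a.e.\ $|s|>R_1$,
\[
Q'(s)=\int_\R\dv\av q\dd t=-\int_\R\av\D\dd t .
\]
Integration from $-\infty$ and from $+\infty$ yields \eqref{Q}.
\end{proof}

\subsection{Estimates on unit discs}

\begin{lemma}\label{Lmm-Osc}
For $|x|\ge R_1$,
\begin{gather}
\|w-\av w(x)\|_{L^6(B_1(x))}\le Cg(x),\label{osc-w}\\
\|P-\av P(x)\|_{L^2(B_1(x))}+|\nabla Z(x)|\le C\big(1+|Z(x)|\big)g(x).\label{osc-P}
\end{gather}
\end{lemma}

\begin{proof}
Write $B=B_1(x)$, $\bar w=\av w(x)$ and $\tilde w=w-\bar w$. In this proof $Z$ and $g$ are evaluated at $x$. Estimate \eqref{osc-w} is the Sobolev--Poincar\'e inequality with a weighted mean. Together with \eqref{g-bound}, it gives $\|u\|_{L^4(B)}\le C(1+|Z|)$.

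Take $\varphi\in H^1_0(B)^2$ of norm one in \eqref{W2}. Since $v=\tilde w+\bar w$ on $B$, equation \eqref{W1} shows that
\[
\int\rho u\cdot\nabla(v\cdot\varphi)=\int\rho u\cdot\nabla(\tilde w\cdot\varphi)+\eps\int\big(\nabla h\cdot\nabla(\bar w\cdot\varphi)+h\,\bar w\cdot\varphi\big).
\]
The absolute value of the right side is at most
\[
C\|u\|_{L^4(B)}\big(\|\nabla u\|_{L^2(B)}+\|\tilde w\|_{L^4(B)}\big)+C\sqrt\eps\,|Z|\,g\le C(1+|Z|)g .
\]
The other terms of \eqref{W2} that do not contain $P$ are bounded by
\[
C\big(1+\|u\|_{L^4(B)}\big)\|\nabla u\|_{L^2(B)}+\eps\|v\|_{L^2(B)}\le C(1+|Z|)g .
\]
Thus $\|\nabla P\|_{H^{-1}(B)}\le C(1+|Z|)g$. Lemma \ref{Lmm-Necas} and the inequality $|\av P(x)-P_B|\le C\|P-P_B\|_{L^2(B)}$ bound the first term in \eqref{osc-P}. The bound for $\nabla Z$ follows from
\[
\partial_jZ(x)=\int_B\partial_j\chi(x-y)\,\big((P,w)(y)-Z(x)\big)\dd y .\qedhere
\]
\end{proof}

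\begin{lemma}\label{Lmm-Coercive}
If $|x|\ge R_1$ and $|Z(x)|\le\delta$, then
\[
\av q(x)\cdot\xi\ge\kappa|Z(x)|^2-Cg(x)^2 .
\]
\end{lemma}

\begin{proof}
On $B_1(x)$ put $Y=(P,w)$, $\tilde Y=Y-Z(x)$ and $\tilde w=w-\av w(x)$. At points where $|Y|>2\delta$ we have
\[
|Y|\le2|\tilde Y|,\qquad |w|^3\le4\delta^3+4|\tilde w|^3\le|Y|^2+4|\tilde w|^3 .
\]
Use \eqref{Phi-upper} at these points and \eqref{Phi-lower} at all others. It follows that, a.e.\ in $B_1(x)$,
\[
\Phi(h,w)\cdot\xi\ge2\kappa|Y|^2-C\big(|\tilde Y|^2+|\tilde w|^3\big).
\]
We average this inequality. Jensen's inequality, Lemma \ref{Lmm-Osc} and $g\le C$ give
\[
\av{\Phi(h,w)}(x)\cdot\xi\ge2\kappa|Z(x)|^2-Cg(x)^2 .
\]
The remaining parts of $q$ satisfy, at $x$,
\[
\av{|\nabla u|\,|w|}\le Cg\,(|Z|+g),\qquad \eps\av{|h|\,|\nabla h|}\le Cg^2 .
\]
Young's inequality finishes the proof.
\end{proof}

\subsection{The $L^2$ estimate on lines}

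Define
\[
z(x)=\big(1-\theta(|x|-R_0)\big)\min\{|Z(x)|,\delta\}.
\]
The first factor vanishes on $B_{R_1}$ and equals $1$ outside $B_{R_2}$. The function $z$ is locally Lipschitz and lies in $L^2(\R^2)$. The gradient of $\min\{|Z|,\delta\}$ vanishes a.e.\ on $\{|Z|\ge\delta\}$. Hence \eqref{osc-P} gives
\begin{equation}\label{grad-z}
|\nabla z|\le C\big(g+\mathbf 1_{B_{R_2}}\big)\quad\text{a.e.},
\end{equation}
and $z\in H^1(\R^2)$. Put
\[
E(s)=\int_\R z^2\dd t,\qquad N(s)=\int_\R\big(g+\mathbf 1_{B_{R_2}}\big)^2\dd t,\qquad J(s)=\int_{\{x\cdot\xi<s\}}\D .
\]
By \eqref{g-bound} and Fubini's theorem,
\begin{equation}\label{N-bound}
\int_\R N(s)\dd s\le C,\qquad N(s)\le2\big(J(s+1)-J(s-1)\big)\le2C_0\quad\text{for }|s|>R_2 .
\end{equation}
Since $z^2\in W^{1,1}(\R^2)$, we have $E\in W^{1,1}(\R)$. We use its continuous representative, which tends to zero at $\pm\infty$. Combine \eqref{grad-z} with the Cauchy--Schwarz inequality, and with the inequality $\|f\|_{L^\infty}^2\le\|f\|_{L^2}\|f'\|_{L^2}$ on $\R$. For a.e.\ $s$ this gives
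\begin{equation}\label{line}
|E'(s)|\le C\sqrt{E(s)N(s)},\qquad \sup_{t\in\R}z(s\xi+t\xi^\perp)^4\le CE(s)N(s).
\end{equation}

\begin{lemma}\label{Lmm-Line}
One has $\sup_{s\in\R}E(s)\le C$ and $\int z^6\le C$.
\end{lemma}

\begin{proof}
For a.e.\ $s$ with $|s|>R_2$, one of the following two cases occurs.

\smallskip
\noindent\emph{Case 1. $|Z|<\delta$ on the whole line $x\cdot\xi=s$.} Then $z=|Z|$ on this line. Integrating Lemma \ref{Lmm-Coercive} in $t$ gives
\begin{equation}\label{case1}
\kappa E(s)\le Q(s)+CN(s).
\end{equation}
By Lemma \ref{Lmm-Q} and \eqref{N-bound}, we have $E(s)\le E_*$ for a constant $E_*>0$ independent of $\eps$.

\smallskip
\noindent\emph{Case 2. $|Z|\ge\delta$ at some point of the line.} Then $\sup_tz=\delta$, and \eqref{line} gives
\begin{equation}\label{case2}
E(s)N(s)\ge\delta^4/C .
\end{equation}

\smallskip
For a.e.\ $|s|>R_2$ with $E(s)>E_*$, we must be in Case 2. For such $s$,
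\[
\frac{|E'|}{E}\le C\sqrt{\frac NE}=\frac{CN}{\sqrt{EN}}\le CN .
\]
The function $L=\log\max\{E/E_*,1\}$ is absolutely continuous and vanishes for large $|s|$. We have just shown that $|L'|\le CN$ a.e.\ on $\{|s|>R_2\}$. Integrating from $-\infty$ and from $+\infty$ and using \eqref{N-bound}, we get $L\le C$, and hence $E\le C$, for $|s|\ge R_2$. This bound extends to $|s|\le R_2$ because $|(\sqrt{1+E})'|\le C\sqrt N$.

Finally, \eqref{line} gives
\[
\int z^6\le C\int_\R E(s)^2N(s)\dd s\le C .\qedhere
\]
\end{proof}

\subsection{Exponential decay upstream}

\begin{lemma}\label{Lmm-Upstream}
There is $\alpha>0$, independent of $\eps$, such that
\[
J(s)+E(s)+N(s)\le Ce^{\alpha s}\qquad\text{for a.e. }s<-R_2 .
\]
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{upstream}
J(s-1)+E(s)\le CN(s)\qquad\text{for a.e. }s<-R_2 .
\end{equation}
By \eqref{Q} and \eqref{average}, $Q(s)\le-J(s-1)$. In Case 1 of the preceding proof, \eqref{upstream} therefore follows from \eqref{case1}. In Case 2, \eqref{case2} and Lemma \ref{Lmm-Line} bound $N(s)$ from below by a positive constant, while the left side of \eqref{upstream} is bounded. This proves the claim.

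By \eqref{upstream}, \eqref{N-bound} and the continuity of $J$,
\[
J(s-1)\le\frac{C}{1+C}\,J(s+1)\qquad\text{for all }s\le-R_2 .
\]
Since $J$ is nondecreasing and $J\le C_0$, iteration gives $J(s)\le Ce^{\alpha s}$ for $s\le1-R_2$. The bounds for $N$ and $E$ then follow from \eqref{N-bound} and \eqref{upstream}.
\end{proof}

\subsection{Closing the estimates: Proof of Lemma \ref{Lmm-Uniform}}\label{Subsec:Close}

We first remove the truncation from $Z$. By Lemma \ref{Lmm-Line}, the set $\{|y|\ge R_1:|Z(y)|\ge\delta\}$ has measure at most $\ell^2$, for some $\ell>0$ independent of $\eps$. Let $|x|\ge R_1$. The disc $B_\ell(x+\ell x/|x|)$ lies in $\{|y|>|x|\}$ and has area greater than $\ell^2$. It therefore contains a point $y$ with $|Z(y)|<\delta$.

The segment from $y$ to $x$ has length at most $2\ell$ and does not meet $B_{R_1}$. Along it, $|\nabla Z|\le C(1+|Z|)$ by \eqref{osc-P} and \eqref{g-bound}. Gr\"onwall's inequality yields
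\begin{equation}\label{Z-bound}
|Z|\le C\ \text{ on }\{|x|\ge R_1\},\qquad\text{and hence}\qquad |Z|\le Cz\ \text{ on }\{|x|\ge R_2\}.
\end{equation}
Together with \eqref{osc-P}, this proves the first bound in \eqref{U3}. Together with \eqref{C0} and the Poincar\'e inequality, it gives
\begin{equation}\label{H1-local}
\|u\|_{H^1(B_R)}\le C_R\qquad\text{for every }R>0 .
\end{equation}

Let $\OO\Subset\Omega$. Since $\Omega$ is connected, we may enlarge $\OO$ to a smooth bounded connected domain, still compactly contained in $\Omega$, that contains a disc $B_1(x)$ with $|x|\ge R_1$. By \eqref{W2} and \eqref{H1-local}, $\|\nabla P\|_{H^{-1}(\OO)}\le C_\OO$. Lemma \ref{Lmm-Necas} bounds $P-P_\OO$, and the first part of \eqref{U3} then bounds the mean $P_\OO$. This proves the second part of \eqref{U3}.

For $|x|\ge R_2$, Lemma \ref{Lmm-Osc} and \eqref{Z-bound} give
\begin{align}
\av{P^2+|w|^2}&\le C(z^2+g^2),\label{av2}\\
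\av{|w|^6+|\rho-\rho_\infty|^6}&\le C(z^6+g^2).\label{av6}
\end{align}
In \eqref{av6} we used $g\le C$ and the following consequence of \eqref{Phi-upper}:
\[
|\rho-\rho_\infty|^6\le C\min\{1,|P|\}^6\le C\big(|\av P(x)|^6+|P-\av P(x)|^2\big).
\]

By \eqref{average}, \eqref{g-bound} and Lemma \ref{Lmm-Line}, integration of \eqref{av6} proves \eqref{U1} outside $B_{R_3}$. In the same way, \eqref{av2} with $\xi=(1,0)$ proves \eqref{U2} outside $B_{R_3}$. Inside $B_{R_3}$, both estimates follow from \eqref{H1-local} and $0\le\rho\le\rho^*$.

Finally, for $s\le-R_3$ the left side of \eqref{U4} is at most
\[
C\int_{-\infty}^{s+1}\big(E(s')+N(s')\big)\dd s'+\mu^{-1}J(s).
\]
Lemma \ref{Lmm-Upstream} now gives \eqref{U4}. \qed

\section{Existence for problem \eqref{NS}: Proof of Theorem \ref{Thm-Existence}}\label{Sec:Existence}

\subsection{Solvability of \eqref{Ap}}

\begin{lemma}\label{Lmm-Approx}
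For every $\eps\in(0,1)$, problem \eqref{Ap} has a solution satisfying \eqref{C0}, with $C_0$ independent of $\eps$.
\end{lemma}

\begin{proof}
Let $\mathcal X=C_c^\infty(\R^2)\times C_c^\infty(\Omega)^2$. Denote by $\mathcal A(h,v;\phi,\varphi)$ the sum of the left sides of \eqref{W1} and \eqref{W2}. For $(h,v)\in\mathcal X$, the function $P(h)$ is $C^1$ with compact support. Since $\dv a=0$,
\[
-\int\rho u\cdot\nabla h=-\int u\cdot\nabla P=\int P\dv v .
\]
Moreover, $(\rho u\cdot\nabla u)\cdot v-\frac12\rho u\cdot\nabla|v|^2=(\rho u\cdot\nabla a)\cdot v$. Hence
\begin{align*}
\mathcal A(h,v;h,v)={}&\eps\big(\|h\|_{H^1}^2+\|v\|_{L^2}^2\big)+\int\St(\nabla v):\nabla v\\
&+\int\St(\nabla a):\nabla v+\int\rho\,\big((a+v)\cdot\nabla a\big)\cdot v .
\end{align*}
The function $\nabla a$ has compact support. By the Cauchy--Schwarz inequality and \eqref{Hopf}, $\int|\nabla a||v|\le C\|\nabla v\|_{L^2}$. Using \eqref{Hopf} once more for the quadratic term, we find
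\begin{equation}\label{coercive}
\mathcal A(h,v;h,v)\ge\eps\big(\|h\|_{H^1}^2+\|v\|_{L^2}^2\big)+\frac\mu2\|\nabla v\|_{L^2}^2-C\|\nabla v\|_{L^2}.
\end{equation}

Choose a sequence in $\mathcal X$ that contains, for each integer $j$, an $H^1$-dense subset of the pairs supported in $B_j$. Let $\mathcal X_n$ be the span of its first $n$ terms. The form $\mathcal A$ is continuous on $\mathcal X_n\times\mathcal X_n$ and linear in the test pair. By \eqref{coercive}, $\mathcal A(h,v;h,v)>0$ on large spheres of $\mathcal X_n$. Brouwer's theorem therefore gives $(h_n,v_n)\in\mathcal X_n$ such that $\mathcal A(h_n,v_n;\cdot,\cdot)=0$ on $\mathcal X_n$. Again by \eqref{coercive},
\[
\|\nabla v_n\|_{L^2}^2+\eps\big(\|h_n\|_{H^1}^2+\|v_n\|_{L^2}^2\big)\le C,
\]
with $C$ independent of $n$ and $\eps$.

For fixed $\eps$, a subsequence converges to a pair $(h,v)$ weakly in $H^1$, a.e., and strongly in $L^m_\loc$ for every $m<\infty$. Then $\varrho(h_n)\to\varrho(h)$ and $P(h_n)\to P(h)$ in every such $L^m_\loc$. Each term of $\mathcal A$ contains at most one derivative of the unknowns, so it passes to the limit for a fixed smooth test pair. By density, \eqref{W1} and \eqref{W2} hold for all the required test functions. Lower semicontinuity gives \eqref{C0}.
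\end{proof}

\subsection{The limit from \eqref{Ap} to \eqref{NS}}

Let $\eps_n\to0$. From now on the index $n$ refers to the corresponding solutions of Lemma \ref{Lmm-Approx}. By Lemma \ref{Lmm-Uniform} and \eqref{H1-local}, we may pass to a subsequence such that
\begin{gather*}
u_n\rightharpoonup u\ \text{ in }H^1_\loc(\R^2),\qquad u_n\to u\ \text{ in }L^m_\loc(\R^2)\ \text{ for all } m<\infty,\\
\rho_n\overset{*}{\rightharpoonup}\rho\ \text{ in }L^\infty(\R^2),\qquad P_n\rightharpoonup\overline P\ \text{ in }L^2_\loc(\Omega).
\end{gather*}
Then $\nabla u\in L^2(\R^2)$, and $\phi u\in H^1_0(\Omega)$ for all $\phi\in C_c^\infty(\R^2)$. By lower semicontinuity, \eqref{U1}--\eqref{U4} hold for the limit, with $w=u-u_\infty$ and with $\overline P$ in place of $P$.

By \eqref{W1} and \eqref{C0}, every $\phi\in H^1(\R^2)$ with bounded support satisfies
\begin{equation}\label{mass-error}
\Big|\int\rho_nu_n\cdot\nabla\phi\Big|\le C\sqrt{\eps_n}\,\|\phi\|_{H^1}.
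\end{equation}
Hence $\dv(\rho u)=0$ in $\R^2$. For $\varphi\in C_c^\infty(\Omega)^2$, write
\[
(\rho_nu_n\cdot\nabla u_n)\cdot\varphi=\rho_nu_n\cdot\nabla(u_n\cdot\varphi)-\rho_nu_n\otimes u_n:\nabla\varphi .
\]
Apply \eqref{mass-error} to $u_n\cdot\varphi$ and to $v_n\cdot\varphi$. The limit of \eqref{W2} is then
\begin{equation}\label{limit-momentum}
\dv(\rho u\otimes u)+\nabla\overline P=\mu\Delta u+\lambda\nabla\dv u\qquad\text{in }\Omega .
\end{equation}
It remains to identify $\overline P$.

\subsection{Strong convergence of the density}

\begin{lemma}\label{Lmm-Strong}
Almost everywhere in $\Omega$, one has $\rho<\rho^*$ and $\overline P=p(\rho)-p_\infty$.
\end{lemma}

\begin{proof}
After a further extraction, $(\rho_n)$ generates a Young measure $(\sigma_x)_{x\in\R^2}$ on $[0,\rho^*]$, and
\[
(\rho_n-\rho)\dv u_n\rightharpoonup\Xi\qquad\text{in }L^2(\R^2).
\]
Set $p(\rho^*)=\infty$. The truncations $\min\{p,k\}$ are continuous on $[0,\rho^*]$. By \eqref{U3} and monotone convergence, $x\mapsto\int p^2\dd\sigma_x$ belongs to $L^1_\loc(\Omega)$. In particular, $\sigma_x(\{\rho^*\})=0$ for a.e.\ $x\in\Omega$. Replacing $p(\rho_n)$ by its truncation produces an error $O(1/k)$ in $L^1_\loc(\Omega)$, uniformly in $n$. The weak limits of $p(\rho_n)$ and $\rho_np(\rho_n)$ are therefore given by integration against $\sigma_x$.

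\smallskip
{\bf Step 1. The effective viscous flux.}
Let $B\Subset\Omega$ be a disc and $\phi\in C_c^\infty(B)$. Solve $\Delta\Psi_n=\rho_n-\rho$ in $B$ with zero boundary values. Then $\Psi_n\rightharpoonup0$ in $W^{2,4}(B)$, so $\nabla\Psi_n\to0$ uniformly. We take $\varphi_n=\phi\nabla\Psi_n$ in \eqref{W2}.

The first and last terms tend to zero because $\varphi_n\to0$ uniformly. The second tends to zero by \eqref{mass-error}, because $v_n\cdot\varphi_n$ is bounded in $H^1$. The viscous term equals
\[
(\mu+\lambda)\int\dv u_n\dv\varphi_n+\mu\int\curl u_n\curl\varphi_n .
\]
Both $\curl\varphi_n$ and $\dv\varphi_n-\phi(\rho_n-\rho)$ tend to zero uniformly. We conclude that
\[
\int\phi\,\big(P_n-(\mu+\lambda)\dv u_n\big)(\rho_n-\rho)\to0 .
\]
In terms of the Young measure, this says that for a.e.\ $x\in\Omega$,
\begin{equation}\label{Xi}
(\mu+\lambda)\,\Xi(x)=\frac12\iint\big(p(r)-p(r')\big)(r-r')\dd\sigma_x(r)\dd\sigma_x(r')\ge0 .
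\end{equation}
On $K$ we have $u_n=0$, and thus $\nabla u_n=0$ a.e. Hence $\Xi\ge0$ a.e.\ in $\R^2$.

\smallskip
{\bf Step 2. Transport of the defect.}
Let $k$ be so large that $\rho_\infty\in[1/k,\rho^*-1/k]$, and let $T_k$ be the nearest-point projection onto this interval. Define
\[
b(r)=r\log\frac r{\rho_\infty}-r+\rho_\infty,\qquad b_k(r)=r\log\frac{T_kr}{\rho_\infty}-T_kr+\rho_\infty .
\]
Then $b_k\in C^1([0,\rho^*])$, and
\[
b_k'(r)=\log\frac{T_kr}{\rho_\infty},\qquad rb_k'(r)-b_k(r)=T_kr-\rho_\infty .
\]
As $k\to\infty$, $b_k\to b$ and $T_kr\to r$ uniformly on $[0,\rho^*]$.

The function $T_k\circ\varrho$ is Lipschitz and nondecreasing. Hence $\beta_n=b_k'(\rho_n)$ belongs to $H^1\cap L^\infty$ and satisfies
\[
|\beta_n|\le C_k,\qquad \nabla\beta_n\cdot\nabla h_n\ge0,\qquad \rho_n\nabla\beta_n=\nabla(T_k\rho_n).
\]
Let $0\le\phi\in C_c^\infty(\R^2)$, and test \eqref{W1} with $\phi\beta_n$. An integration by parts and \eqref{C0} give
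\[
\int b_k(\rho_n)\,u_n\cdot\nabla\phi-\int\phi\,(T_k\rho_n-\rho_\infty)\dv u_n\ge-C_{k,\phi}\sqrt{\eps_n}.
\]
Let $n\to\infty$ and then $k\to\infty$. With $\overline b(x)=\int b\dd\sigma_x$, we obtain
\[
\int\overline b\,u\cdot\nabla\phi\ge\int\phi\,\big((\rho-\rho_\infty)\dv u+\Xi\big).
\]
On the other hand, Lemma \ref{Lmm-DL} applied to $b_k$ gives, as $k\to\infty$,
\[
\int b(\rho)\,u\cdot\nabla\phi=\int\phi\,(\rho-\rho_\infty)\dv u .
\]
The defect $\Theta=\overline b-b(\rho)$ therefore satisfies
\begin{equation}\label{defect}
\int\phi\,\Xi\le\int\Theta\,u\cdot\nabla\phi .
\end{equation}

\smallskip
{\bf Step 3. The defect vanishes.}
The function $b$ is convex and $0\le b(r)\le C|r-\rho_\infty|^2$. Thus $0\le\Theta\le\overline b\le C$. Apply \eqref{Phi-upper}, \eqref{U2} and \eqref{U4} with $\xi=(1,0)$ to the sequence $\rho_n$. They show that $\Theta$ is integrable on every half-plane $\{x_1<s\}$. Since $u-u_\infty\in L^6(\R^2)$, the function $\Theta|u|$ is also integrable there.

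Take $\phi=\theta(x_1/R)\,\theta(|x|/R')$ in \eqref{defect}, and let $R'\to\infty$. Since $\theta'\le0$ and $\max\{-u_1,0\}\le U^{-5}|u-u_\infty|^6$, we get
\[
\int\theta(x_1/R)\,\Xi\le\frac1R\int\theta'(x_1/R)\,\Theta\,u_1\le\frac CR\int|u-u_\infty|^6 .
\]
Letting $R\to\infty$ shows that $\Xi=0$. As $p$ is strictly increasing, \eqref{Xi} implies that $\sigma_x$ is a Dirac mass for a.e.\ $x\in\Omega$. This mass is located at $\rho(x)$ and not at $\rho^*$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Existence}]
By \eqref{limit-momentum} and Lemma \ref{Lmm-Strong}, the limit $(\rho,u)$ is a weak solution. Properties \eqref{main-L6} and \eqref{main-strip} follow from \eqref{C0}, \eqref{U1} and \eqref{U2}.
\end{proof}

\section{Behaviour at infinity: Proof of Theorem \ref{Thm-Far}}\label{Sec:Far}

In this section $P=p(\rho)-p_\infty$ and $w=u-u_\infty$. We begin with an interior estimate, which again uses the effective viscous flux of \cite{Lions}.

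\begin{lemma}\label{Lmm-Regularity}
Let $(\rho,u)$ be a weak solution, let $B'\Subset B\Subset\Omega$ be concentric discs, and let $2<m<\infty$. Then
\[
\|P\|_{L^m(B')}+\|u\|_{W^{1,m}(B')}\le C .
\]
Apart from the data, $C$ depends only on $m$, on the two radii, and on an upper bound for $\|P\|_{L^2(B)}+\|u\|_{H^1(B)}$.
\end{lemma}

\begin{proof}
By the continuity equation, $\dv(\rho u\otimes u)=\rho u\cdot\nabla u=:f$. This function is bounded in $L^{m_*}(B)$, where $m_*=2m/(m+2)\in(1,2)$. Put $G=P-(\mu+\lambda)\dv u$ and $\omega=\curl u$. The momentum equation reads $\nabla G-\mu\nabla^\perp\omega=-f$, so
\[
\Delta G=-\dv f,\qquad \mu\Delta\omega=\curl f .
\]
Interior elliptic estimates bound $G$ and $\omega$ in $W^{1,m_*}_\loc(B)$, and hence in $L^m_\loc(B)$.

For $k\ge1$ and $r\in[0,\rho^*]$, set
\[
\pi_k(r)=\min\{(p(r)-p_\infty)_+,k\},\qquad \tilde b_k(r)=r\int_0^r\frac{\pi_k(s)^{m-1}}{s^2}\dd s .
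\]
The function $\pi_k$ is continuous and nondecreasing, and it vanishes on $[0,\rho_\infty]$. Therefore $\tilde b_k\in C^1([0,\rho^*])$, and
\[
r\tilde b_k'-\tilde b_k=\pi_k^{m-1},\qquad 0\le\tilde b_k\le\frac{\rho^*}{\rho_\infty}\,\pi_k^{m-1}.
\]
Let $0\le\eta\in C_c^\infty(B)$, and write $\pi_k$ for $\pi_k(\rho)$. We have $\pi_k^m\le\pi_k^{m-1}P$ and $P=G+(\mu+\lambda)\dv u$. Lemma \ref{Lmm-DL} with the test function $\eta^m$ then gives
\begin{align*}
\int(\eta\pi_k)^m&\le\int\eta^m\pi_k^{m-1}G+(\mu+\lambda)\int\tilde b_k(\rho)\,u\cdot\nabla(\eta^m)\\
&\le C\int(\eta\pi_k)^{m-1}\big(\eta|G|+|u||\nabla\eta|\big).
\end{align*}
By H\"older's inequality, $\|\eta\pi_k\|_{L^m}$ is bounded independently of $k$. Since $P\ge-p_\infty$, letting $k\to\infty$ bounds $P$ in $L^m_\loc(B)$. Now $\dv u=(P-G)/(\mu+\lambda)$ and $\curl u$ are both bounded in $L^m_\loc(B)$. The interior estimate for the div--curl system completes the proof.
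\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Far}]
The local regularity follows from Lemma \ref{Lmm-Regularity}. By \eqref{main-L6} and \eqref{U3}, that lemma applies with a uniform constant to $B=B_1(x)$ and $B'=B_{1/2}(x)$ for $|x|\ge R_2$. A covering argument gives
\begin{equation}\label{uniform-reg}
\sup_{|x|\ge R_3}\big(\|P\|_{L^m(B_1(x))}+\|w\|_{W^{1,m}(B_1(x))}\big)<\infty\qquad\text{for every }m<\infty .
\end{equation}
With $m=4$, the Gagliardo--Nirenberg inequality yields
\begin{equation}\label{GN}
|w(x)|\le C\|w\|_{L^2(B_1(x))}^{1/3}\qquad\text{for }|x|\ge R_3 .
\end{equation}
Since $w\in L^6$, it follows that $w(x)\to0$ as $|x|\to\infty$. Since $\rho-\rho_\infty\in L^6$, the functions $P(x+\cdot)$ tend to zero in measure on $B_1$. They are bounded in $L^{m+1}(B_1)$ by \eqref{uniform-reg}, so they tend to zero in $L^m(B_1)$. This proves (1).

For (2), consider the unit vectors $\xi_\pm=\M^{-1}(1,\pm\sqrt{\M^2-1})$. Each of them is a limit of admissible directions. If $y\notin\mathcal W$, then $y\cdot\xi_+<0$ or $y\cdot\xi_-<0$, and so $y\cdot\xi<0$ for some admissible $\xi$. By compactness of $\Gamma\cap\partial B_1$, there are admissible directions $\xi^{(1)},\dots,\xi^{(k)}$ and a number $\tau>0$ such that
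\[
\min_{1\le j\le k}x\cdot\xi^{(j)}\le-\tau|x|\qquad\text{for all }x\in\Gamma .
\]
For each $x\in\Gamma$, the disc $B_1(x)$ thus lies in one of the half-planes $\{y:y\cdot\xi^{(j)}<1-\tau|x|\}$. For large $|x|$, the assertion follows from \eqref{U4} and \eqref{GN}.
\end{proof}

\section{The extension field: Proof of Lemma \ref{Lmm-Hopf}}\label{Sec:Hopf}

\begin{proof}[Proof of Lemma \ref{Lmm-Hopf}]
We use Hopf's logarithmic cutoff. Since $K$ need not be smooth, we first check the required Hardy inequality.

\smallskip
{\bf Step 1. Hardy's inequality.} We claim that
\begin{equation}\label{Hardy}
\int_{\Omega\cap\{d<1\}}\frac{|f|^2}{d^2}\le C\int|\nabla f|^2\qquad\text{for all }f\in H^1_0(\Omega).
\end{equation}
Ancona's theorem \cite{Ancona} states that
\[
\int_\OO\frac{|f|^2}{\dist(\cdot,\partial\OO)^2}\le16\int_\OO|\nabla f|^2
\]
for every simply connected domain $\OO\subsetneq\mathbb C$ and every $f\in C_c^\infty(\OO)$.

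It suffices to prove \eqref{Hardy} for $f\in C_c^\infty(\Omega)$, with $d$ replaced by the distance $d'$ to one of the connected sets $K'$ that make up $K$. Identify $\R^2$ with $\mathbb C$ and translate so that $0\in K'$. Put
\[
\ell=\min\Big\{1,\max_{y\in K'}|y|\Big\}>0,\qquad \OO=\mathbb C\setminus\{1/y:\ y\in K',\ y\ne0\}.
\]
The complement of $\OO$ in the Riemann sphere is compact and connected, and it contains $\infty$ and at least one other point. Hence Ancona's theorem applies to each component of $\OO$.

Let $0<d'(x)<1$. There is $y\in K'$ with $|x-y|\le3d'(x)$ and $|y|\ge\ell|x|/2$. Indeed, if $|x|\ge2d'(x)$, take a point of $K'$ nearest to $x$. Otherwise take $y\in K'$ with $|y|=\ell d'(x)$, which exists by connectedness. It follows that
\[
\dist(1/x,\partial\OO)\le\frac{|x-y|}{|x||y|}\le\frac{6\,d'(x)}{\ell|x|^2}.
\]
The map $x\mapsto1/x$ has Jacobian $|x|^{-4}$ and preserves the Dirichlet integral. Applying Ancona's theorem to $f(1/\cdot)$ proves \eqref{Hardy}.

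\smallskip
{\bf Step 2. The cutoff.} By \cite[Chapter VI, Theorem 2]{Stein}, there is $\tilde d\in C^\infty(\Omega)$ with
\[
d\le\tilde d\le Cd,\qquad |\nabla\tilde d|\le C,\qquad |\nabla^2\tilde d|\le C/d .
\]
For $0<\tau<1$, put $\zeta=\theta(\tau\log(1/\tilde d))$ in $\Omega$ and $\zeta=0$ on $K$. This function is smooth, vanishes near $K$, and equals $1$ on $\{d\ge e^{-1/\tau}\}$. It satisfies $|\nabla\zeta|\le C\tau/d$ and $|\nabla^2\zeta|\le C\tau/d^2$, with $C$ independent of $\tau$.

Define $a=\nabla^\perp(-Ux_2\,\zeta)$. Then $\dv a=0$, the field $a$ vanishes near $K$, and $a=u_\infty$ on $\{d\ge1\}$. Since $x_2$ is linear and is bounded on $\{d<1\}$,
\[
|\nabla a|\le C\tau\,d^{-2}\,\mathbf 1_{\{d<1\}}\qquad\text{in }\Omega .
\]
By \eqref{Hardy}, inequality \eqref{Hopf} holds once $\tau$ is small enough.
\end{proof}

\end{document}
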